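# Deterministic maximal matching and (Δ+1)-coloring in near-logarithmic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic LOCAL algorithms for maximal matching, $(\Delta+1)$-vertex coloring and $(2\Delta-1)$-edge coloring that run in $\tilde O(\log n)$ rounds. For maximal matching this is optimal up to a $\mathrm{poly}(\log\log n)$ factor. We also compute a maximal independent set (MIS) in $\tilde O(\log^{3/2}n)$ rounds. The best previous bound for all four problems was $\tilde O(\log^{5/3}n)$. The main tool fixes the nodes' random strings in $O(\log n)$ rounds, without a network decomposition, so that they remain usable in every state the algorithm may later reach.

## 1. Introduction

In the LOCAL model, the nodes of an $n$-node graph $G$ of maximum degree $\Delta$ communicate in synchronous rounds. Message size and local computation are unrestricted. Nodes have distinct identifiers in $[N]$ for a known $N=\mathrm{poly}(n)$, which we assume exceeds a large constant. The notation $\tilde O$ hides $\mathrm{poly}(\log\log N)$ factors.

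### Previous results

Maximal matching, MIS and the two coloring problems have had $O(\log n)$-round randomized algorithms since 1986 [1, 2, 3].

Deterministically, Hańćkowiak, Karoński and Panconesi [4] solved maximal matching in $O(\log^4n)$ rounds, and Fischer [5] in $O(\log^2\Delta\log n)$ rounds. The latter bound was extended to coloring [6] and MIS [7]. Ghaffari and Grunau then solved all four problems in $\tilde O(\log^2n)$ rounds [8], and later in $\tilde O(\log^{5/3}n)$ rounds [9]. Papers from October 2026 still list this as the best bound in terms of $n$ [10, 11].

Maximal matching and MIS require $\Omega(\log n/\log\log n)$ deterministic rounds [12].

### New results

All algorithms below are deterministic and work on arbitrary graphs.

**Theorem 1.** A maximal matching can be computed in $O(\log n\,(\log\log n)^2)$ rounds. With [12], its deterministic complexity is therefore $\tilde\Theta(\log n)$.

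**Theorem 2.** A $(\Delta+1)$-vertex coloring can be computed in $O(\log n\,(\log\log n)^3)$ rounds. Applied to the line graph, this gives a $(2\Delta-1)$-edge coloring in the same time.

**Theorem 3.** An MIS can be computed in $\tilde O(\log^{3/2}n)$ rounds.

Theorem 3 does not reach the lower bound, and no matching lower bound is known for Theorem 2. The algorithms use large messages and exhaustive local search.

### The idea

All nodes share a fixed table with $N^3$ random strings for each identifier. The input graph may depend on this table. However, the graph has a short description, so it can spoil only a few entries. Nodes find and discard the spoiled entries locally. After that, *every* combination of the remaining strings works, so the nodes never have to agree on a seed.

The proof combines three classical ideas: a union bound over all inputs, as in Chang, Kopelowitz and Pettie [13]; disjoint occurrences, as in Erdős and Tetali [14]; and ball growing [15].

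### Results we use

We use standard Chernoff–Hoeffding bounds and three published results.

**(F1) Defective coloring [6].** Given nonnegative edge weights and $0<\delta\le1$, one can compute in $O(1/\delta+\log^*N)$ rounds an $O(1/\delta)$-coloring whose monochromatic edges carry at most a $\delta$ fraction of the weight.

**(F2) Almost-clique decomposition [16, 17].** For small $\varepsilon$ and $\Delta\ge\mathrm{poly}(1/\varepsilon)$, one can partition the nodes in $O(1)$ rounds into *sparse nodes* and *almost-cliques* with these properties:

- The neighborhood of a sparse node spans at most $(1-\Omega(\varepsilon^2))\binom\Delta2$ edges.
- An almost-clique has $(1\pm\varepsilon)\Delta$ nodes. Each member has at most $\varepsilon\Delta$ neighbors outside it and at most $\varepsilon\Delta$ non-neighbors inside it.

**(F3) Low-degree partition [8].** For $\alpha\le\log n$, one can compute in $\tilde O(\alpha^2\log n)$ rounds a partition into parts of diameter $O(\alpha)$ such that each node has neighbors in at most $2^{\tilde O(\log n)/\alpha}$ parts.

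Theorem 1 needs only (F1). Throughout, deleted nodes continue to relay messages.

## 2. Reusable randomness

An *instance* consists of the network, its local inputs, and a set of *agents*, each hosted at a node. Distances between agents are distances between their hosts. All our instances have $\mathrm{poly}(N)$-bit descriptions. After enlarging $N$ polynomially, we may assume that agents have distinct names in $[N]$ and that there are at most $2^N$ instances.

Each agent $v$ will receive a *string* $\omega_v$ from a finite set $\Omega$. A *state* $\tau$ gives labels from $[N]$ to some of the agents. These agents form its *support*, and $|\tau|$ is their number.

A *test of radius $t\ge1$ and error $p$* is a fixed computable rule that declares some agents outside the support to be *fooled by $\tau$*. It must satisfy two conditions.

1. Whether $v$ is fooled depends only on $\omega_v$, on the instance within distance $t$ of $v$, and on the labels and strings of the support agents within distance $t$ of $v$.
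2. For every $\tau$ and every choice of the other strings, a uniformly random $\omega_v$ makes $v$ fooled with probability at most $p$.

**Lemma 4 (main lemma).** Let $k\ge1$ be an integer, let $0<\delta\le1$, and put $\beta=N^{1/k}/\delta$. Given a test of radius $t$ and error at most $N^{-13\beta}$, one can choose all strings deterministically in $O(tk)$ rounds so that **every** state $\tau$ fools at most $\delta|\tau|$ agents.

*Proof.* An *obstruction at node $y$* is a pair $(A,\tau)$ such that:

- $A$ is a nonempty set of agents within distance $2tk$ of $y$;
- the support of $\tau$ is disjoint from $A$ and lies within distance $t$ of $A$;
- $|\tau|\le\beta|A|$.

The obstruction *occurs* if $\tau$ fools every agent of $A$.

**Step 1: if the conclusion fails, some obstruction occurs.** Suppose $\tau$ fools more than $\delta|\tau|$ agents. For a set $A$, let $\Gamma(A)$ be the set of support agents within distance $t$ of $A$. Choose an inclusion-minimal set $T$ of fooled agents with $|T|>\delta|\Gamma(T)|$.

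Let $y$ host an agent of $T$, and let $A_j$ be the part of $T$ within distance $2tj$ of $y$. Since $|T|\le N$, some $j<k$ has $|A_{j+1}|\le N^{1/k}|A_j|$. The sets $\Gamma(A_j)$ and $\Gamma(T\setminus A_{j+1})$ are disjoint. By minimality of $T$,
$$\delta|\Gamma(A_j)|\le\delta|\Gamma(T)|-\delta|\Gamma(T\setminus A_{j+1})|<|T|-|T\setminus A_{j+1}|\le N^{1/k}|A_j|.$$
So $A_j$, with the restriction of $\tau$ to $\Gamma(A_j)$, is an occurring obstruction.

**Step 2: a good table exists.** Fill a table with $N$ rows and $q=N^3$ columns with independent uniform strings. Row $v$ belongs to agent $v$.

Fix an instance and a node $y$. A *witness* is an obstruction $(A,\tau)$ at $y$, together with one cell in the row of each agent in $A$ or in the support. The witness *occurs* if the obstruction occurs for the strings in those cells.

Consider witnesses with $|A|=s$. Each has at most $2\beta s$ cells. Each occurs with probability at most $N^{-13\beta s}$, because the agents of $A$ are fooled independently once the support strings are fixed. There are at most $N^s(N(N+1))^{\beta s}\le N^{4\beta s}$ such obstructions. Writing $|w|$ for the number of cells of a witness $w$, we get
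$$\sum_w2^{|w|}\Pr[w\text{ occurs}]\le\sum_{s\ge1}N^{4\beta s}(2q)^{2\beta s}N^{-13\beta s}\le\sum_{s\ge1}N^{-\beta s}\le1.$$

Let $X$ be the sum of $\prod_{w\in F}2^{|w|}$ over all families $F$ of pairwise cell-disjoint occurring witnesses. Cell-disjoint witnesses are independent, so
$$\mathbb E X\le\prod_w\bigl(1+2^{|w|}\Pr[w\text{ occurs}]\bigr)\le e.$$
By Markov's inequality, the probability that some such family covers at least $3N$ cells is at most $e2^{-3N}$. There are at most $N2^N$ choices of instance and node. Hence there is a table for which this never happens. All nodes compute the lexicographically first such table.

**Step 3: choosing the strings.** Each node $y$ collects its radius-$O(tk)$ neighborhood. It chooses a maximal family of cell-disjoint occurring witnesses at $y$, *forbids* their cells, and informs the agents concerned.

Fewer than $3N^2\le q$ cells are forbidden in the whole network. So each agent can take the first unforbidden cell in its row.

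Suppose an obstruction at some node $y$ occurred for these strings. The chosen cells would form an occurring witness disjoint from $y$'s family, contradicting maximality. Step 1 completes the proof. ∎

We use three conventions when applying the lemma.

- A test may read a label of the tested agent itself. Formally, that label is stored at a second agent on the same node.
- Two tests can be imposed at once, since their union is a test whose error is at most the sum of their errors.
- Strings are sequences of uniform integers in $[N!]$. Each integer, by taking a remainder, selects a uniform element of any nonempty ordered set of size at most $N$.

With $k=\lceil\log N\rceil$ and constant $t$ and $\delta$, the lemma takes $O(\log N)$ rounds and requires error $N^{-C}$ for a constant $C$.

## 3. Local rounding

We use the rounding method of [5, 6, 7] in the following form.

Let $P$ be a multilinear polynomial of degree at most 4 in $\mathrm{poly}(N)$ variables. The variables of each monomial are hosted within distance $t$ of each other, and their hosts know its coefficient. Obtain $Q$ from $P$ by deleting the terms of degree at most one and replacing the other coefficients by their absolute values.

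We always reduce polynomials using $z_i^2=z_i$. Then $P(x)$ is the expectation of $P(z)$ for independent bits $z_i$ with means $x_i$.

**Lemma 5.** Given values $x_i\in\{2^{-s},\dots,\frac12,1\}$ and $0<\varepsilon\le1$, one can compute bits $z_i$ with $P(z)\le P(x)+\varepsilon Q(x)$ in $O(t(s^2/\varepsilon+s\log^*N))$ rounds.

*Proof.* For $j=s,\dots,1$, we double or set to zero every variable currently equal to $2^{-j}$. Put $\theta_j=\varepsilon j/s$.

Give each pair of variables a weight equal to the current total value of the monomials of $Q$ containing both. The weights sum to at most $6Q(x)$. Apply (F1) with $\delta=\varepsilon/(192s)$. Ignore all monomials containing two variables of the same color; their value in $Q$ is at most $6\delta Q(x)$.

The rest of $P+\theta_{j-1}Q$ is affine in each color class. Process the classes in order, letting each variable to be rounded make a choice that does not increase this function.

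Each ignored monomial is multiplied by a factor in $[0,16]$. Its coefficient in $P+\theta_{j-1}Q$ is, in absolute value, at most twice its coefficient in $Q$. So the new vector $x'$ satisfies
$$P(x')+\theta_{j-1}Q(x')\le P(x)+(\theta_{j-1}+192\delta)Q(x)=P(x)+\theta_jQ(x).$$
Chaining these inequalities proves the lemma. ∎

**Corollary 6.** In a graph of maximum degree at most $D\ge2$ with total vertex weight $W$, one can find an independent set of weight at least $W/(8D)$ in $O(\log^2D+\log D\log^*N)$ rounds.

*Proof.* Use
$$P(z)=-\sum_aw_az_a+\sum_{ab\in E}\min(w_a,w_b)z_az_b.$$
Give all variables the same power of two in $(\frac1{4D},\frac1{2D}]$, and take $\varepsilon=1$. The quadratic coefficients sum to at most $DW/2$, so Lemma 5 gives $P(z)\le-W/(8D)$. Drop the lighter endpoint of each edge between selected vertices. The remaining weight is at least $-P(z)$. ∎

## 4. Maximal matching: proof of Theorem 1

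We derandomize a proposal algorithm in the style of Israeli and Itai [3]. The same strings serve in every phase.

**The test.** Let $K=\Theta(\log N)$ with a large constant. A label is a pair consisting of a number in $[N]$ and a bit. Orient each edge between labeled nodes toward the endpoint with the larger pair (number, identifier). Let $X$ be the set of nodes with bit 1.

A labeled node that has out-neighbors uses its string to make $K$ independent uniform *proposals* to them. It is fooled if at most half of its out-neighbors lie in $X$, but more than $3K/4$ of its proposals go to $X$. This has probability at most $e^{-K/8}$.

Apply Lemma 4 once, with $\delta=1/20$. This takes $O(\log N)$ rounds.

**One phase.** Suppose the graph on the unmatched nodes has $m$ edges and degrees $d(v)$. Write $\mathrm{vol}(S)=\sum_{v\in S}d(v)$.

1. Orient each edge toward the endpoint with the larger pair (degree, identifier).
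2. Each node with an out-neighbor makes the $K$ proposals determined by its string.
3. Each node accepts $K$ of the proposals it receives, or all of them if it receives fewer. The *weight* of a proposal is the degree of its receiver.
4. Apply Corollary 6 to the accepted proposals, where two are adjacent if they share a node. Add the result to the matching.

**Claim.** The accepted proposals have total weight at least $Km/8$.

*Proof.* Let $X$ be the set of nodes receiving at least $K$ proposals. If $\mathrm{vol}(X)\ge m/8$, the proposals accepted by $X$ suffice. So assume $\mathrm{vol}(X)<m/8$.

For $j\ge1$, let $\tau_j$ label each unmatched node of degree at least $j$ with its degree and its membership in $X$. If $d(v)\ge j$, all out-neighbors of $v$ are labeled. So the proposals of $v$ under $\tau_j$ are its actual proposals.

Let $F$ be the set of nodes fooled by $\tau_1$. Those of degree at least $j$ are also fooled by $\tau_j$. Therefore
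$$\mathrm{vol}(F)=\sum_{j\ge1}|\{v\in F:d(v)\ge j\}|\le\delta\sum_{j\ge1}|\tau_j|=m/10.$$

Nodes with more than half of their out-neighbors in $X$ have total out-degree at most $2\,\mathrm{vol}(X)<m/4$. After excluding these nodes and $F$, the remaining proposers have total out-degree at least $m/2$. Each sends at least $K/4$ proposals outside $X$. All of these are accepted, and each has weight at least the sender's degree. ∎

Each node is in at most $2K$ accepted proposals, so Corollary 6 applies with $D=4K$. It gives a matching of weight at least $m/256$. Deleting the matched nodes removes at least $m/512$ edges.

Thus $O(\log N)$ phases suffice, each taking $O((\log\log N)^2)$ rounds. ∎

## 5. Coloring: proof of Theorem 2

### 5.1 Sparsifying conflicts

A *conflict system* consists of $\mathrm{poly}(N)$ *tasks* hosted at nodes. Task $v$ has a nonempty cyclically ordered list $O_v$ of at most $\mathrm{poly}(N)$ *options*. Options of different tasks within distance $O(1)$ may *conflict*.

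Give each option of $v$ mass $1/|O_v|$. The *load* of an option is the total mass of the options conflicting with it.

Given offsets $r_1,\dots,r_K$ and a *shift* $j$, a task has $K$ *entries*: the options at positions $r_1+j,\dots,r_K+j$. Entries are counted with multiplicity.

**Lemma 7.** Suppose all loads are at most $\eta>0$. Let $0<\gamma\le1/2$, let $K=\lceil C\gamma^{-1}\log N\rceil$ for a large constant $C$, and let $D=128\eta K/\gamma$. In $O(\log N)$ rounds one can choose offsets with the following property.

For every set $U$ of tasks and every choice of shifts, call an entry *congested* if it conflicts with more than $D$ entries of tasks in $U$. Then at least half of the tasks in $U$ have at most $\gamma K$ congested entries.

*Proof.* The strings encode the offsets. A state labels a set $R$ of tasks with shifts. For $v\notin R$, let $M_v$ be the set of options of $v$ that conflict with more than $D/2$ entries of tasks in $R$.

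Declare $v$ fooled if $M_v$ has mass at most $\gamma/4$, but some shift puts at least $\gamma K/2$ of its entries in $M_v$. The error is at most $\mathrm{poly}(N)e^{-\gamma K/12}$. Apply Lemma 4 with $\delta=1/16$.

Fix $U$ and the shifts. Call $v\in U$ *bad* if it has more than $\gamma K$ congested entries. Choose $R\subseteq U$ uniformly at random.

If $v\notin R$, each congested entry of $v$ lies in $M_v$ either for $R$ or for its complement in $U\setminus\{v\}$. So with probability at least $1/4$, a given bad task lies outside $R$ and has at least $\gamma K/2$ entries in $M_v$. Fix an $R$ for which this holds for at least a quarter of the bad tasks.

Each of these tasks is fooled or has $M_v$ of mass above $\gamma/4$. At most $|U|/16$ tasks are fooled. By the load bound, the sets $M_v$ have total mass at most
$$\frac{\eta K|R|}{D/2}\le\frac{\gamma|U|}{64}.$$
So at most $|U|/16$ of them have mass above $\gamma/4$. Hence at most $|U|/2$ tasks are bad. ∎

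**Corollary 8.** With all shifts zero, $O(\log N)$ further rounds suffice to designate all but at most $\gamma K$ entries of each task as *good*, with the following properties:

- Each good entry $a$ has a set $\mathrm{out}(a)$ of at most $D$ entries that conflict with it.
- Of any two conflicting good entries, one lies in the out-set of the other.

In particular, if all loads are at most $c/\log N$ for a small constant $c$, then all tasks can choose pairwise non-conflicting options in $O(\log N)$ rounds.

*Proof.* Start with $U$ equal to the set of all tasks. Simultaneously remove all tasks having at most $\gamma K$ congested entries. Their uncongested entries become good, and $\mathrm{out}(a)$ records the conflicts of $a$ in $U$ just before the removal. Repeat. Each step at least halves $U$.

For the last statement take $\gamma=1/2$. Then $D<1$, so good entries never conflict. ∎

**Lemma 9 (halving).** Consider a list-coloring instance with colors in $[\mathrm{poly}(N)]$. Suppose each uncolored node has at most $L$ available colors, and has more available colors than uncolored neighbors. In $O(\log N(\log\log N)^2)$ rounds one can extend the coloring so that each uncolored node has at most $L/2$ available colors.

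*Proof.* Call a node *active* while it is uncolored and has more than $L/2$ available colors. The tasks are the initially active nodes, and their options are their initially available colors. Equal colors at adjacent nodes conflict. All loads are at most 2. Apply Lemma 7 once with $\gamma=1/4$, so that $D=1024K$.

Let $U$ be the active set at the start of a phase. At least half of the options of each $v\in U$ are still available. By averaging, $v$ can choose a shift with at least $K/2$ available entries.

By Lemma 7, at least $K|U|/8$ entries are both available and uncongested. Join two of them if they conflict or belong to the same node. This graph has degree $O(K)$, so Corollary 6 colors $\Omega(|U|)$ nodes. After $O(\log N)$ phases, no active node remains. ∎

Extending a coloring preserves the condition that available colors outnumber uncolored neighbors, so Lemma 9 can be iterated. If $\Delta\le\log^{C_0}N$ for a constant $C_0$, then $O(\log\log N)$ halvings prove Theorem 2.

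From now on assume $\Delta>\log^{C_0}N$, with $C_0$ large. Apply (F2) with $\varepsilon=\log^{-2}N$.

### 5.2 Sparse nodes

Let $H$ be the graph induced by the sparse nodes, and put $\sigma=\log^{-5}N$. In this subsection, neighborhoods are taken in $H$.

Call $u$ *needy* if its degree exceeds $(1-\sigma)\Delta$. By (F2), its neighborhood then contains at least $\sigma\Delta^2$ non-adjacent pairs. The *savings* of $u$ is its number of colored neighbors minus the number of distinct colors they use. We first give every needy node savings $\Delta/\mathrm{polylog}\,N$. This derandomizes the slack generation used in [16].

**Setup.** Put $m=\lceil\log N\rceil+1$ and $b=\lfloor\sigma\Delta/(10m)\rfloor$. Reserve $m$ disjoint *blocks* of $b$ colors.

Each node of $H$ is a task whose options are all $\Delta+1$ colors, so loads are at most 1. Apply Lemma 7 and Corollary 8 with
$$\gamma=\frac{\sigma b}{32(\Delta+1)}.$$
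Both $K$ and $D$ are $\mathrm{polylog}\,N$, with exponents independent of $C_0$.

When choosing the offsets, impose a second test. Its labels are colors, each optionally *flagged*. Let $M(w)$ be the set of colors that label nodes $x$ within distance 2 of $w$, where either the label is flagged or $x\ne w$ is a non-neighbor of $w$.

Declare $w$ fooled if $|M(w)|\ge\sigma b/16$ but at most $\gamma K$ of its entries lie in $M(w)$. The expected number of such entries is at least $2\gamma K$, so the error is at most $e^{-\gamma K/4}$. In particular, a node with $|M(w)|\ge\sigma b/16$ and no good entry in $M(w)$ is fooled.

**Claim.** Let $u$ be needy with at most $\sigma\Delta/5$ colored neighbors. Then in each block, at least $b/2$ colors occur as good entries at two non-adjacent uncolored neighbors of $u$.

*Proof.* Let $S$ be the set of uncolored neighbors of $u$. It contains at least $\sigma\Delta^2/2$ non-adjacent pairs. So the set $Y\subseteq S$ of nodes with at least $\sigma\Delta/2$ non-neighbors in $S$ has size at least $\sigma\Delta/2$.

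Suppose the set $F$ of colors in the block that lack the stated property has size above $b/2$. Greedily build a maximal set $X\subseteq Y$ with distinct colors $c(x)\in F$, where $c(x)$ is a good entry of $x$.

*Case 1: $|X|<b/4$.* Place the colors of $F\setminus c(X)$ as flagged labels on distinct neighbors of $u$. By maximality, no node of $Y\setminus X$ has a good entry among these more than $b/4$ colors. So at least $\sigma\Delta/4$ nodes are fooled.

*Case 2: $|X|\ge b/4$.* Label each $x\in X$ with $c(x)$, unflagged. By averaging, at least $\sigma\Delta/4$ nodes $w\in S$ have at least $\sigma|X|/4\ge\sigma b/16$ non-neighbors in $X$. By the definition of $F$, such a node has no good entry in $M(w)$, so it is fooled.

In both cases, a state with at most $b<\sigma\Delta/4$ labels fools at least $\sigma\Delta/4$ nodes. This contradicts Lemma 4. ∎

**Trials.** Add to each $\mathrm{out}(a)$ the other entries of the same node. Let $p$ be the largest power of two not exceeding $1/(64(D+K))$, and put $\mu=\lceil b/2\rceil p^2$. Then $\mu=\Delta/\mathrm{polylog}\,N$, and $\mu\ge32$ by the choice of $C_0$.

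Call a needy node *served* once its savings reaches $\mu/4$. We run one trial for each block. An unserved needy node has at most $mb+\mu/4\le\sigma\Delta/5$ colored neighbors. So it can choose $\lceil b/2\rceil$ pairs of entries as in the claim, with distinct colors from the current block.

Introduce a bit $z_a$ for each good entry of this block at an uncolored node. Keep a selected entry if no entry of its out-set is selected. The kept entries properly extend the coloring.

For an unserved needy node $u$, define the following sums over its chosen pairs $\{a,a'\}$:
$$Z_u=\sum z_az_{a'},\qquad Y_u=\sum z_az_{a'}\sum_{e\in\mathrm{out}(a)\cup\mathrm{out}(a')}z_e.$$
Here entries without a bit count as zero. The savings of $u$ grows by at least $Z_u-Y_u$. So if $u$ remains unserved, the nonnegative quantity
$$P_u=4(Z_u/\mu-1)^2+4Y_u/\mu$$
is at least 1.

For independent bits of mean $p$, we have $\mathbb EP_u\le4/\mu+8(D+K)p\le1/4$. The corresponding value of $Q$ is $O(1)$. Lemma 5, with a small constant accuracy parameter, therefore makes $\sum_uP_u$ at most half the number of unserved needy nodes.

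Each trial takes $O((\log\log N)^2)$ rounds and halves that number. After $m$ trials, all needy nodes are served.

Now every uncolored node of $H$ has $\Delta/\mathrm{polylog}\,N$ available colors, however the rest of $H$ is colored. For needy nodes this follows from their savings, and for the others from their degree. So $O(\log\log N)$ halvings color all of $H$.

### 5.3 Almost-cliques

We use same-colored pairs of non-neighbors, as in [17], and short recolorings, as in [18].

**Pairs.** In an almost-clique $A$, let $a_w$ be the number of non-neighbors of $w$ in $A\setminus\{w\}$, and let $a$ be the average of these numbers. A maximal matching of non-adjacent pairs has size at least $a|A|/(4\varepsilon\Delta)\ge2a$. Choose $r=\lceil2a\rceil$ disjoint non-adjacent pairs.

Contract the chosen pairs in all almost-cliques. The graph on the contracted pairs has degree at most $5\varepsilon\Delta$, and each pair has at least $\Delta+1-2\varepsilon\Delta$ common available colors. One halving with $L=\Delta+1$ therefore colors every pair.

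**Leaving few uncolored nodes.** Apply $O(\log\log N)$ further halvings, until each uncolored node has at most $\varepsilon\Delta$ available colors. Call the resulting coloring $\varphi$.

Suppose $A$ has $t\ge1$ uncolored nodes. Any one of them has at most $\varepsilon\Delta-1$ uncolored neighbors, so $t\le2\varepsilon\Delta$. It also sees at least $(1-2\varepsilon)\Delta$ distinct colors inside $A$. Hence at least $(1-5\varepsilon)\Delta$ nodes have a color that is unique within $A$.

Let $W$ consist of those uniquely colored nodes $w$ with $a_w\le r$. By Markov's inequality, $|W|\ge\Delta/3$.

For $w\in W$, let $F_w$ be the set of colors used neither in $A$ nor by a neighbor of $w$. At most $|A|-t-r$ colors are used in $A$. The node $w$ has at most $\Delta-(|A|-1-a_w)$ neighbors outside $A$. Thus
$$|F_w|\ge t+r-a_w\ge t.$$

**Claim.** There are disjoint color sets $C_1,\dots,C_t$, each meeting $F_w$ for at least $|W|/8$ nodes $w\in W$.

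*Proof.* Use each color that lies in at least $|W|/8$ of the sets $F_w$ as a singleton. Suppose $t'>0$ sets are still needed. Each $F_w$ contains at least $t'$ other colors; retain exactly $t'$ of them. This gives $t'|W|$ incidences between nodes and colors.

Build the remaining sets one at a time. While the current set covers fewer than $|W|/8$ nodes, add an unused color that has at least one incidence, with at least half of its incidences at uncovered nodes.

Each set then covers fewer than $|W|/4$ nodes and consumes at most $|W|/2$ incidences. So at least $t'|W|/2$ incidences are always unused. Whenever a color is to be added, at most $t'|W|/8$ of these are at covered nodes. Hence a suitable color always exists. ∎

**Finishing.** Make the $i$-th uncolored node $u$ of $A$ a task. It has one option for each $w\in W$ such that $F_w$ meets $C_i$ and no neighbor of $u$ outside $A$ has color $\varphi(w)$. This option gives $u$ the color $\varphi(w)$ and recolors $w$ with one fixed color of $F_w\cap C_i$.

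Each task has at least $\Delta/24-\varepsilon\Delta\ge\Delta/30$ options. Each option on its own preserves properness.

Options of different tasks conflict if they use the same $w$, or if they assign the same color to adjacent nodes. Any conflict-free choice of one option per task completes the coloring. It remains to bound the load of an option.

- Inside one almost-clique, options of different tasks with different $w$ assign different colors. So there are at most $t\le2\varepsilon\Delta$ conflicting options there.
- Each pair (node, color) is assigned by at most one option in the whole system. An option colors two nodes, each with at most $\varepsilon\Delta$ outside neighbors. So it conflicts with at most $2\varepsilon\Delta$ options in other almost-cliques.

All loads are therefore at most $120\varepsilon=o(1/\log N)$. Corollary 8 finishes the coloring in $O(\log N)$ rounds.

The running time is dominated by the $O(\log\log N)$ halvings. This proves Theorem 2. ∎

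## 6. Maximal independent set: proof of Theorem 3

Put $\ell=\lceil\log^{1/4}N\rceil$ and $B=2^\ell$. Note that $B$ exceeds every fixed power of $\log N$. Write $\mathcal N[S]$ for the closed neighborhood of $S$.

We first compute the partition (F3) with $\alpha=\ell$, in $\tilde O(\ell^6)$ rounds. Each node has neighbors in at most $\rho=2^{\tilde O(\ell^3)}$ parts.

The algorithm then runs $O(\ell^3)$ *epochs* of $\tilde O(\ell^3)$ rounds each. An epoch draws a sample of the nodes and finds a *small* independent set that covers most edges of the sample. Because this set is small, Lemma 4 shows that it covers most edges of the whole graph.

We use the greedy hitting-set bound: any $\mathrm{poly}(N)$ sets of size at least $D>0$ in a universe of size $u$ have a hitting set of size $O(u\log N/D)$.

### 6.1 Assigning nodes to few centers

The next lemma is a variant of the pipelined hitting set of [8].

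**Lemma 10.** Suppose there are at most $U_1$ elements and at most $U_2$ clients, where $U_1$ and $U_2$ are known. Each client has a set of at least $D$ elements within distance $t$, and $D$ exceeds a large constant. In $O(t\log D\log^*N)$ rounds one can choose at most $U_1D^{-1/15}$ elements that hit the sets of all but $U_2D^{-10}$ clients.

*Proof.* Run $T=\lfloor(\log D)/14\rfloor$ steps, each selecting some elements. Client $u$ maintains a set $C_u$, initially its whole set. If at least a $1/128$ fraction of $C_u$ is selected, it replaces $C_u$ by the selected part. Otherwise it records a *failure*. Thus $|C_u|\ge\sqrt D$ throughout.

Let $h(v)$ count the selections of element $v$, and let $f(u)$ count the failures of client $u$. With $\kappa=2^{302}$, define weights $w_v=16^{h(v)}/U_1$ and $w_u=\kappa^{f(u)}/U_2$. Their sum $\Phi$ is initially at most 2.

If $z$ indicates the selected elements, a step increases $\Phi$ by at most
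$$P(z)=16\sum_vw_vz_v+4\kappa\sum_uw_u\Bigl(\frac{64}{|C_u|}\sum_{v\in C_u}z_v-1\Bigr)^2.$$
At $x\equiv1/64$ we have $P(x)\le\Phi/4$ and $Q(x)\le4\kappa\Phi$. Lemma 5 with $\varepsilon=1/(8\kappa)$ ensures that $\Phi$ at most doubles. So finally $\Phi\le2^{T+1}$.

Output the elements with $h(v)\ge T/2$. There are at most $2U_12^{-T}$ of them. A client that is not hit has $f(u)>T/2$, so there are at most $2U_22^{-150T}$ such clients. Both bounds suffice for large $D$. ∎

**Lemma 11.** Suppose at most $U$ clients each have a set $X_u$ of at least $D>0$ neighbors, and $|\bigcup_uX_u|\le U$, where $U$ and $D$ are known. In $\tilde O(\ell^3)$ rounds one can assign all but $U/B^2$ clients to centers within distance $O(\log\log N)$, using at most $BU/D$ centers.

*Proof.* Each client chooses a part of the partition that contains at least $D/\rho$ elements of $X_u$. Each part greedily hits these subsets. This assigns every client to an adjacent center, using at most $\xi U/D$ centers with $\xi=O(\rho\log N)$.

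While $\xi>B$, do the following.

1. Attach each element of a remaining client's set to the center of one such client.
2. Call a center *popular* if at least $D/\sqrt\xi$ elements are attached to it. There are at most $\sqrt\xi\,U/D$ popular centers.
3. A client with an element attached to a popular center moves to that center.
4. The elements of every other client are attached to more than $\sqrt\xi$ distinct centers. Apply Lemma 10 to these sets of centers. Clients that are hit move to a selected center, and the rest are dropped.

This replaces $\xi$ by $\sqrt\xi+\xi^{29/30}\le\xi^{0.99}$. It drops at most $U/B^5$ clients and increases the distance bound by 2. There are $O(\log\log N)$ iterations, each taking $\tilde O(\ell^3)$ rounds. ∎

### 6.2 A Luby step with small output

This is the rounding of Luby's step from [7], with an added penalty on size.

**Lemma 12.** Consider an oriented graph whose vertices have values $x_a$ that are powers of two in $[2^{-O(\ell)},1/16]$. Suppose the out-neighbors of each vertex have total value at most $1/16$. Each client $y$ has a weight $w_y\ge0$ and a vertex set $X_y$ of total value at least $1/100$. Edges and sets have diameter $O(1)$ in $G$.

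Given known bounds $\sum_ax_a\le\chi$ and $\sum_yw_y\le\Psi$, one can find in $\tilde O(\ell^2)$ rounds an independent set $J$ with $|J|\le1001\chi$ that hits clients of total weight at least $\sum_yw_y/160-\Psi/1000$.

*Proof.* Trim each $X_y$ so that its value $x(X_y)$ lies in $[1/100,1/8]$. Given bits $z$, let $J$ be the set of selected vertices with no selected out-neighbor. The function
$$f_y(z)=\sum_{a\in X_y}z_a\Bigl(1-\sum_{b\in X_y\setminus\{a\}}z_b-\sum_{a\to b}z_b\Bigr)$$
is at most the indicator that $J$ meets $X_y$.

Apply Lemma 5, with $\varepsilon=1$, to
$$P=\frac{\Psi}{1000\chi}\sum_az_a-\sum_yw_yf_y.$$
Here $Q(x)\le\frac3{16}\sum_yw_y\,x(X_y)$. Hence $-P(z)\ge\sum_yw_y/160-\Psi/1000$, which gives the bound on the weight hit. Since $\sum_yw_yf_y\le\Psi$, it also gives $|J|\le1001\chi$. ∎

We use the lemma as follows. Suppose a quantity $\Phi\le\Psi$ satisfies $\Phi/2\le\sum_yw_y\le\Phi$, and falls by at least the weight hit. Then its new value is at most $(1-1/500)\Psi$. So $O(\ell)$ repetitions reduce the known bound on $\Phi$ by any fixed power of $B$.

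### 6.3 One epoch

Let $M$ be a known bound on the number of remaining edges, initially $N^2$. Fix the degrees at the start of the epoch, and orient each edge toward the endpoint with the larger pair (degree, identifier). *Band $i$* consists of the nodes with degree in $[B^i,B^{i+1})$.

The epoch has 22 *passes*, one for each residue of $i$ modulo 22. A pass handles its bands in parallel. It adds an independent set to the output and deletes that set's closed neighborhood. We show that afterwards at most $22M/B$ remaining edges have their tail in any one handled band.

There are at most $\log N$ bands, so the epoch replaces $M$ by $M/\sqrt B$. After $O(\ell^3)$ epochs only isolated nodes remain, and they join the MIS.

Fix a band $i$. Neighborhoods now refer to the graph remaining at the start of its pass. Set
$$d=B^i,\quad U=2M/d,\quad s=\lceil d/B^4\rceil,\quad K=B^{14},\quad \Lambda=B^8,\quad \Sigma=KU/s.$$
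At most $U$ nodes have degree at least $d$. Also $KU/d\le\Sigma\le KB^4U/d$.

**Groups.** Let $T$ be the set of remaining nodes of the band with at least $d/B$ remaining out-neighbors. Apply Lemma 11 to their out-neighborhoods. Each center splits its clients into *groups* of exactly $s$ nodes, leaving out at most $s-1$.

There are at most $B^2U/d$ centers. So at most $2U/B^2$ nodes of $T$ are ungrouped.

**Samples.** Each group is an agent. Its string selects $K$ independent uniform members, called *samples*. There are at most $\Sigma$ samples, counted with multiplicity.

A state specifies two node sets $Z$ and $I$. Define
$$W(Z,I)=\{v\in T\setminus\mathcal N[Z\cup I]:\ v\text{ has at least }d/B\text{ out-neighbors outside }\mathcal N[I]\}.$$
A group is fooled if at least $s/B^2$ of its members, but fewer than $K/(2B^2)$ of its samples, lie in $W(Z,I)$.

This test has radius $O(\log\log N)$ and error at most $\exp(-B^{12}/8)$. Apply Lemma 4 with $\delta=B^{-10}$ and with $k=O(\ell^3)$ chosen so that $\beta\le B^{11}$. The error is small enough, and the cost is $\tilde O(\ell^3)$ rounds.

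**Discarding samples.** Join two samples of the band if their nodes are equal or adjacent. Discard the samples of degree above $B^{22}$ in this *sample graph*. By the greedy hitting-set bound, they all lie in $\mathcal N[Z_0]$ for some set $Z_0$ of at most $B^{-21}\Sigma$ nodes of the band. We have $|\mathcal N[Z_0]|\le dB|Z_0|\le U/B^2$. The set $Z_0$ is used only in the analysis.

Let $Z_1$ be the set of nodes sampled by higher bands in this pass. Also discard the samples in $\mathcal N[Z_1]$. This makes the outputs of different bands non-adjacent.

A higher band with parameter $d'\ge B^{22}d$ has at most $KB^4Ud/d'^2$ samples, each of degree below $d'B$. Summing over these bands gives $|Z_1|\le2B^{-40}\Sigma$ and $|\mathcal N[Z_1]|\le U/B^2$. Put $Z=Z_0\cup Z_1$.

**Choosing the independent set.** We build the band's output $I$ in two stages. Each repetition applies Lemma 12 with $\chi=\Sigma/\Lambda$, adds the nodes of $J$ to $I$, and removes the samples in $\mathcal N[I]$.

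*Stage 1.* Orient the current sample graph toward larger degree, breaking ties by name. Call a sample *heavy* if its degree is at least $\Lambda$. Let $\Phi$ count the edges with a heavy head. Initially $\Phi\le B^{22}\Sigma$.

Let $x_a$ be the largest power of two not exceeding $1/(16\max(\deg a,\Lambda))$. The clients are the heavy samples with at least a third of their edges incoming. A client's set consists of its in-neighbors, which have total value at least $1/96$. Its weight is its in-degree.

Every other heavy sample has in-degree less than half its out-degree, and its out-edges are counted by $\Phi$. So the clients have total weight between $\Phi/2$ and $\Phi$.

After $O(\ell)$ repetitions, $\Phi\le\Sigma/B^4$. Discard the remaining heavy samples, of which there are at most $\Sigma/B^4$.

*Stage 2.* The sample graph now has degree below $\Lambda$. Take $x_a=1/(16\Lambda)$.

Consider pairs $(a,w)$, where $a$ is a surviving sample and $w\notin\mathcal N[I]$ is an out-neighbor of its node. The clients are the nodes $w$ that lie in at least $\Lambda$ pairs. A client's set consists of the samples paired with it, and its weight is their number.

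Let $\Phi$ be the total client weight, initially at most $\Sigma dB\le KB^5U$. After $O(\ell)$ repetitions, $\Phi\le U$. Every possible $w$ has degree at least $d$, so at most $(\Lambda+1)U$ pairs remain in total.

**From the sample to the band.** Let $W=W(Z,I)$. A sample in $W$ was either discarded at the end of Stage 1 or survived Stage 2. Each survivor in $W$ lies in at least $d/B$ pairs. So the number of samples in $W$ is at most
$$\Sigma/B^4+(\Lambda+1)UB/d\le2\Sigma/B^4.$$

We have $|I|=O(\ell\Sigma/\Lambda)$, so $|Z\cup I|\le B^{-7}\Sigma$. Now count the grouped nodes of $W$.

- By Lemma 4, at most $B^{-17}\Sigma=U/(sB^3)$ groups are fooled. They contain at most $U/B^2$ nodes.
- Groups with fewer than $s/B^2$ members in $W$ contribute at most $U/B^2$ nodes.
- Every other group has at least $K/(2B^2)$ samples in $W$. There are at most $4U/(sB^2)$ such groups, containing at most $4U/B^2$ nodes.

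Adding the ungrouped nodes of $T$ and the nodes of $\mathcal N[Z]$ gives at most $10U/B^2$ exceptional nodes. Every other node of the band is deleted or has fewer than $d/B$ remaining out-edges. So the number of remaining edges with their tail in the band is at most
$$\frac{10U}{B^2}\,dB+U\frac dB=\frac{22M}B.$$

Each epoch takes $\tilde O(\ell^3)$ rounds. The total is $\tilde O(\ell^6)=\tilde O(\log^{3/2}n)$, which proves Theorem 3. ∎
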